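\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}

\title[Complete manifolds of positive isotropic curvature]{The fundamental group of complete manifolds of positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

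\begin{document}

\begin{abstract}
We prove that every word hyperbolic subgroup of the fundamental group of a complete manifold of positive isotropic curvature, of dimension $\geq 4$, is virtually free. In particular there is no surface subgroup of genus $\geq 2$. If the isotropic curvature is uniformly positive and the Ricci curvature is bounded below, then every finitely generated subgroup is virtually free. The same conclusions hold under weaker curvature conditions, which gives new results for compact manifolds as well. The proof uses an $L^1$ Bochner inequality for two-forms, valid in both even and odd dimensions.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

This paper concerns the fundamental groups of manifolds of positive isotropic curvature (PIC) that are complete but need not be compact. All manifolds are connected and without boundary. Our main result is:

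\begin{thm}\label{thm:main}
Let $M$ be a complete $n$-dimensional Riemannian manifold, $n\geq 4$, with positive isotropic curvature.
\begin{enumerate}
\item[(i)] Every word hyperbolic subgroup of $\pi_1(M)$ is virtually free. In particular, $\pi_1(M)$ does not contain the fundamental group of a compact Riemann surface of genus $\geq 2$.
\item[(ii)] If the isotropic curvature is bounded below by a positive constant and the Ricci curvature is bounded below, then every finitely generated subgroup of $\pi_1(M)$ is virtually free. In particular, genus one is excluded too.
\end{enumerate}
\end{thm}

For compact $M$ with $n\geq5$, surface subgroups were excluded by Fraser \cite{F} in genus one and by Fraser and Wolfson \cite{F-W} in higher genus. Both proofs destabilize an area minimizing surface. Li and Wang \cite{L-W} have recently shown that every closed minimal surface in a PIC manifold is unstable on some finite cover. On a noncompact manifold, however, a minimizing sequence can escape to infinity.

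Gromov \cite{G2} and Schoen conjectured that the fundamental group of a compact PIC manifold is virtually free. Ricci flow with surgery established this for $n=4$ \cite{C-T-Z} and for $n\geq12$ \cite{Br,H1}, and Chow and Wang \cite{C-W1} treated $n=5,6$ using minimal two-spheres. Brendle and Tsiamis \cite{B-T} have now extended to every dimension the classification of compact PIC manifolds without nontrivial incompressible space forms. For noncompact manifolds the closest results we know are those of Huang \cite{H2,H3}, for $n=4$ and $n\geq12$. They assume uniformly positive isotropic curvature, two-sided curvature bounds and a positive injectivity radius. Part (i) needs none of these assumptions. Part (ii) allows unbounded curvature and collapse, and Remark \ref{rem:example} shows that new topology then appears. We do not know whether (ii) holds without its two extra hypotheses. In particular we do not settle whether an arbitrary complete PIC manifold can contain $\Z\oplus\Z$ in its fundamental group.

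\bigskip

We now describe the curvature conditions. Extend the metric to $T_pM\otimes\mathbb C$ as a complex bilinear form $(\cdot,\cdot)$ and as a Hermitian product $\la\cdot,\cdot\ra$. A complex two-plane $\pi$ is {\em isotropic} if $(\cdot,\cdot)$ vanishes on it. Its curvature is $K(\pi)=\la R(v,w)\bar w,v\ra$, where $v,w$ is a unitary basis of $\pi$. Following Micallef and Moore \cite{M-M}, $M$ has PIC if $K(\pi)>0$ for all isotropic $\pi$.

We use only a consequence of this condition. Write the Hodge Laplacian on two-forms as $\Delta=d\delta+\delta d=\nabla^*\nabla+\cR$, and let $m=[n/2]$. In a suitable orthonormal frame a two-form is
\begin{equation}\label{eq:normal}
\omega=\sum_{i=1}^m\lambda_i\,e^{2i-1}\wedge e^{2i},\qquad \lambda_1\geq\dots\geq\lambda_m\geq0,\qquad |\omega|^2=\sum\lambda_i^2 .
\end{equation}
If $n$ is odd, let $\nu=e_n$ and $Y=\lambda_m\nu$. The vector $Y$ is determined by $\omega$ up to sign. We identify vectors with one-forms.

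\begin{defn}
$M$ is {\em Bochner positive} if there is a continuous function $\kappa>0$ such that one of the following holds on all of $M$:
\begin{enumerate}
\item[(A)] $\la\cR\omega,\omega\ra\geq\kappa|\omega|^2$ for all two-forms $\omega$;
\item[(B)] $n$ is odd and $\la\cR\omega,\omega\ra-\Ric(Y,Y)\geq\kappa|\omega|^2$ for all two-forms $\omega$;
\item[(C)] $n=4$, $M$ is oriented, and $\la\cR\omega,\omega\ra\geq\kappa|\omega|^2$ for all self-dual $\omega$.
\end{enumerate}
It is {\em uniformly} Bochner positive if $\kappa$ can be taken constant.
\end{defn}

PIC implies (A) in even dimensions, by Micallef and Wang \cite{M-W} and Seaman \cite{Se}. We show in Lemma \ref{lem:pic} that it implies (B) in odd dimensions. Theorem \ref{thm:main} is therefore a special case of the next result.

\begin{thm}\label{thm:bochner}
Let $M$ be complete and Bochner positive, $n\geq4$. Then every word hyperbolic subgroup of $\pi_1(M)$ is virtually free. If $M$ is uniformly Bochner positive and its Ricci curvature is bounded below, then every finitely generated subgroup is virtually free. In particular, a compact Bochner positive manifold has virtually free fundamental group.
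\end{thm}

The compact case of this theorem does not follow from the classification of PIC manifolds. For example, $S^3\times S^3$ satisfies (A) and $S^3\times S^4$ satisfies (A) and (B), while neither has a PIC metric \cite{M-M}. Condition (C) is the half-PIC condition of Richard and Seshadri \cite{R-S}, and it holds for every anti-self-dual metric of positive scalar curvature. Earlier restrictions on fundamental groups under (A) were obtained by Elworthy, Li and Rosenberg \cite{E-L-R}, from $L^\infty$ estimates on the universal cover.

The second assertion of Theorem \ref{thm:bochner} comes from a quantitative statement.

\begin{thm}\label{thm:width}
Let $M$ be complete and Bochner positive with constant $\kappa$, $n\geq4$, and let $\Ric\geq-K$. Let $\sigma$ be a path in the universal cover $\Mt$ such that the unit balls centered on $\sigma$ have volume at least $v>0$. Then every minimizing geodesic joining the endpoints of $\sigma$ stays within distance
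$$C(n,\kappa,K)\big(1+\log^+(1/v)\big)$$
of $\sigma$. If all unit balls of $\Mt$ have volume at least $v$, then a bound of the same form holds for the Urysohn $1$-width of $\Mt$.
\end{thm}

Gromov conjectured a width bound in terms of the isotropic curvature alone, and Chow and Wang \cite{C-W2} disproved it. The logarithm in the distance bound has the optimal order (Remark \ref{rem:example}).

The proofs replace minimal surfaces by two-forms $\beta$ solving $\Delta\beta=d\alpha$ on $\Mt$, and rest on an $L^1$ estimate for $\beta$. In odd dimensions $\cR$ need not be positive under PIC. We compensate by subtracting the Bochner formula of the one-form $Y$, which depends nonlinearly on $\beta$. For hyperbolic subgroups we then build a partition of unity out of $|\beta|$ and use it to turn a bounded cocycle into a differential form, an idea modeled on Gromov's smoothing technique \cite{G1}. This produces an equivariant projection onto the summable cycles of the Cayley graph, which cannot exist for a one-ended group. Under a lower Ricci bound the $L^1$ estimate improves to exponential decay, and this gives Theorem \ref{thm:width}.

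\section{Proof of the theorems}

We begin with the passage from PIC to Bochner positivity.

\begin{lem}\label{lem:pic}
Suppose $K(\pi)\geq\kappa>0$ for all isotropic planes at a point. Then at that point {\rm(A)} holds if $n$ is even and {\rm(B)} holds if $n$ is odd.
\end{lem}

\begin{proof}
Write $\omega$ as in (\ref{eq:normal}). Put $z_i=(e_{2i-1}+\sqrt{-1}\,e_{2i})/\sqrt2$ and $H_i(w)=\la R(z_i,w)\bar w,z_i\ra$, and let
$$T_{ij}=(\lambda_i+\lambda_j)^2H_i(z_j)+(\lambda_i-\lambda_j)^2H_i(\bar z_j)\geq2\kappa(\lambda_i^2+\lambda_j^2).$$
The standard expression for $\cR$ in this frame (see \cite{M-W}) is
$$\la\cR\omega,\omega\ra=2\sum_{i<j}T_{ij}+2\sum_i\lambda_i^2H_i(\nu),$$
where the last sum is absent for even $n$. This proves the even case.

Let $n$ be odd. Fix $i<m$, and set $a=\lambda_i+\lambda_m$, $b=\lambda_i-\lambda_m$. For each $\theta$ the vector
$$w_\theta=ae^{\sqrt{-1}\theta}z_m+be^{-\sqrt{-1}\theta}\bar z_m+\sqrt{-2ab}\;\nu$$
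satisfies $(w_\theta,w_\theta)=(w_\theta,z_i)=0$, so $H_i(w_\theta)\geq0$. Averaging over $\theta$ gives $T_{im}+2(\lambda_i^2-\lambda_m^2)H_i(\nu)\geq0$. Since $\Ric(\nu,\nu)=2\sum_i H_i(\nu)$,
$$\la\cR\omega,\omega\ra-\Ric(Y,Y)=2\sum_{i<j}T_{ij}+2\sum_{i<m}(\lambda_i^2-\lambda_m^2)H_i(\nu)\geq\sum_{i<j}T_{ij}\geq\kappa|\omega|^2. \qedhere$$
\end{proof}

From now on $M$ is complete and Bochner positive, and we work on $\Mt$, which we orient. In case (B) we fix the sign of $Y$ by taking the frame in (\ref{eq:normal}) positively oriented. In cases (A) and (C) we put $Y=0$, and in case (C) the forms $\omega$ and $\beta$ below are self-dual. In all cases let
$$u=(|\omega|^2-|Y|^2)^{1/2},\qquad Q(\omega)=\la\cR\omega,\omega\ra-\Ric(Y,Y)\geq\kappa|\omega|^2 .$$
Then $|\omega|/\sqrt2\leq u\leq|\omega|$. Both $u$ and $Y$ are Lipschitz functions of $\omega$. For $u$ this holds because the $\lambda_i$ are Lipschitz. The map $\omega\mapsto Y$ is continuous, and off a proper algebraic subset it is smooth with derivative bounded by one, by (\ref{eq:diff}) below.

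For a smooth $\omega$, define the one-form $J$ by
$$\la\xi,J\ra=u\la\xi,du\ra+\la dY,\xi\wedge Y\ra-\delta Y\,\la\xi,Y\ra,$$
and set
$$\cE_0=|\nabla\omega|^2-|\nabla Y|^2+|dY|^2+|\delta Y|^2,\qquad \cE_1=\cE_0-u^{-1}\la du,J\ra .$$
If $f$ is Lipschitz with compact support, the Bochner formulas for $\omega$ and $Y$ read
\begin{align*}
\int\la\Delta\omega,f\omega\ra&=\int f\big(|\nabla\omega|^2+\la\cR\omega,\omega\ra\big)+\tfrac12\la df,d|\omega|^2\ra,\\
\int\la dY,d(fY)\ra+\delta Y\,\delta(fY)&=\int f\big(|\nabla Y|^2+\Ric(Y,Y)\big)+\tfrac12\la df,d|Y|^2\ra .
\end{align*}
Subtracting them gives
\begin{equation}\label{eq:bochner}
\int f\la\Delta\omega,\omega\ra=\int f\big(Q(\omega)+\cE_0\big)+\la df,J\ra .
\end{equation}
Dimension five needs a correction term. In case (B) with $n=5$, let
$$\cF_\vt=\frac1{4u}\Big\la d*\omega,\ \big(dY-(1+\vt)u^{-1}du\wedge Y\big)\wedge\omega\Big\ra,\qquad\vt=0,1 .$$
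In all other cases let $\cF_\vt=0$. Almost everywhere on $\{\omega=0\}$ the derivatives of $\omega$, $Y$ and $u$ vanish, and we set $\cE_\vt=\cF_\vt=0$ there.

\begin{lem}\label{lem:pointwise}
There is $c=c(n)>0$ such that, almost everywhere:
\begin{enumerate}
\item $\cE_0\geq|du|^2+|dY|^2+|\delta Y|^2$;
\item $\cE_\vt\geq\cF_\vt$ for $\vt=0,1$, provided that $d\omega=0$ in case {\rm(B)};
\item $\cE_1\geq c|du|^2$ on the set where $d\omega=0$ and $\delta\omega=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In cases (A) and (C), (1) and (2) are Kato's inequality, and (3) is the refined Kato inequality for closed and coclosed forms \cite{C-G-H}. Assume we are in case (B).

We may compute as if the $\lambda_i$ and the frame in (\ref{eq:normal}) were smooth. Indeed, the two-forms with a given pattern of equalities in $\lambda_1\geq\dots\geq\lambda_m\geq0$ form a submanifold $S$, along which the normal form can locally be chosen smoothly. In a local oriented orthonormal trivialization, compose $\omega$ with a smooth local retraction onto $S$. This does not change $\omega$, $Y$, $u$ on the set $\{\omega\in S\}$, so it does not change their first derivatives at almost every point of that set. By homogeneity we may also assume that $u^2=\sum_{j<m}\lambda_j^2=1$ at the point considered.

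Let $D_i$ be the span of $e_{2i-1},e_{2i}$, and let $P_i$ be the projection onto $D_i$. Call a component $(\nabla_c\omega)(e_a,e_b)$ {\em mixed} if $e_a$ and $e_b$ lie in two different planes $D_i$. Let $\mathfrak m$ be the sum of the squares of the mixed components with $a<b$. Since $(\nabla\omega)(e_{2i-1},e_{2i})=d\lambda_i$ and $(\nabla\omega)(\cdot,\nu)=-\omega(\cdot,\nabla\nu)$,
\begin{equation}\label{eq:diff}
|\nabla\omega|^2-|\nabla Y|^2=\sum_{j<m}|d\lambda_j|^2+\sum_{i<m}(\lambda_i^2-\lambda_m^2)|P_i\nabla\nu|^2+\mathfrak m .
\end{equation}
This proves (1), and hence (2) when $\vt=0$ and $m\geq3$.

Now let $d\omega=0$. Set
$$\sigma_i=\sum_{e_a\in D_i}\la\nabla_a\nu,e_a\ra,\quad t_i=d\nu(e_{2i-1},e_{2i}),\quad\tau=\sum_{j<m}\sigma_j,\quad\bar\sigma=\sum_{j<m}\lambda_j^2\sigma_j .$$
The equation $d\omega(\nu,e_{2j-1},e_{2j})=0$ says that $\nu(\lambda_j)=-\lambda_j\sigma_j$. Hence $\nu(u)=-\bar\sigma$ and $\delta Y=-\lambda_m\tau$. For a frame vector $e_a\in D_i$ we write, suppressing the index $a$,
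$$\xi_j=e_a(\lambda_j),\quad k=\la\nabla_\nu\nu,e_a\ra,\quad p=e_a(u)=\sum_{j<m}\lambda_j\xi_j,\quad Z=dY(e_a,\nu)=\xi_m-\lambda_mk .$$
Let $a'$ denote the other index in the plane of $e_a$. Then
\begin{equation}\label{eq:div}
\pm\,\delta\omega(e_{a'})=\xi_i-\lambda_ik-B,
\end{equation}
where $\pm B$ is the sum of the $2m-2$ mixed components $(\nabla_b\omega)(e_b,e_{a'})$ with $b\leq 2m$, $e_b\notin D_i$. For $j\neq i$, the equation $d\omega(e_a,e_{2j-1},e_{2j})=0$ expresses $\xi_j$ as a signed sum of the two mixed components $(\nabla_b\omega)(e_{b'},e_a)$, $e_b\in D_j$. As $a$ and $j$ vary, no mixed component is used twice. Therefore
$$\mathfrak m\geq\sum_{a\leq2m}\Big(\frac12\sum_{j\neq i}\xi_j^2+\frac{B^2}{2m-2}\Big).$$
We also have $|P_i\nabla\nu|^2\geq\frac12(\sigma_i^2+t_i^2)+\sum_{e_a\in D_i}k^2$ and $|dY|^2\geq\sum_aZ^2+\lambda_m^2\sum_it_i^2$. Altogether $\cE_\vt\geq\cE^t+\cE^\nu+\sum_{a\leq2m}\cE^a$, where
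\begin{align*}
\cE^t&=\tfrac12\sum_i(\lambda_i^2+\lambda_m^2)t_i^2,\\
\cE^\nu&=\sum_{j<m}\lambda_j^2\sigma_j^2+\tfrac12\sum_{j<m}(\lambda_j^2-\lambda_m^2)\sigma_j^2+\lambda_m^2\tau^2-\vt(\bar\sigma^2-\lambda_m^2\tau\bar\sigma),\\
\cE^a&=\sum_{j<m}\xi_j^2+\tfrac12\sum_{j\neq i}\xi_j^2+(\lambda_i^2-\lambda_m^2)k^2+\frac{B^2}{2m-2}+Z^2-\vt(p^2+\lambda_mZp).
\end{align*}

Clearly $\cE^\nu\geq0$ if $\vt=0$. If $\vt=1$ we use, with sums over $j<m$,
$$\sum\lambda_j^2\sigma_j^2-\bar\sigma^2=\sum\lambda_j^2(\sigma_j-\bar\sigma)^2\geq\lambda_m^2\sum(\sigma_j-\bar\sigma)^2$$
and obtain
\begin{equation}\label{eq:nu}
\cE^\nu\geq\tfrac12\sum(\lambda_j^2-\lambda_m^2)\sigma_j^2+\lambda_m^2\Big(\sum\sigma_j^2+\tau^2-\tau\bar\sigma+(m-1)\bar\sigma^2\Big)\geq\tfrac12\bar\sigma^2 .
\end{equation}

{\em Suppose $m\geq3$ and $\vt=1$.} Let $\sum'$ denote summation over $j<m$, $j\neq i$, and put $W=\sum'\lambda_j^2$. This sum is not empty, so $W\geq\lambda_m^2$ and $Z^2-\lambda_mZp\geq-Wp^2/4$. By the Cauchy--Schwarz inequality,
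$$p^2\leq\Big(1-\tfrac27W\Big)\Big(\sum_{j<m}\xi_j^2+\tfrac25\sum\nolimits'\xi_j^2\Big).$$
Since $\frac27>\frac14$ and $\frac25<\frac12$, it follows that
\begin{equation}\label{eq:horizontal}
\cE^a\geq c\Big(Wp^2+\sum\nolimits'\xi_j^2+(\lambda_i^2-\lambda_m^2)k^2+B^2\Big).
\end{equation}
This proves (2) for $m\geq3$.

{\em Suppose $m=2$.} Then $\lambda_1=1$ and $p=\xi_1$. Put $s=\lambda_2$, $X=s\xi_1$ and $U=(1+\vt)X-Z$. Let $\{i,j\}=\{1,2\}$ and $e_a\in D_i$. The two four-forms paired in the definition of $\cF_\vt$ have coefficients $\xi_i-\lambda_ik-B$ and $-\lambda_jU$ on $e^a\wedge e^{2j-1}\wedge e^{2j}\wedge\nu$. On $e^1\wedge\dots\wedge e^4$ they have coefficients $t_1+st_2$ and $s^2t_1+st_2$. Accordingly $\cF_\vt=\cF^t+\sum_a\cF^a$, and
$$\cF^t=\tfrac14(t_1+st_2)(s^2t_1+st_2)\leq\tfrac12(t_1^2+s^2t_2^2)\leq\cE^t .$$
For $e_a\in D_1$ we have $sk=\xi_2-Z$, so
\begin{multline*}
\cE^a-\cF^a\geq(1-s^2)k^2\\+\Big[(1-\vt)X^2+Z^2-\vt XZ+\tfrac12\xi_2^2+\tfrac12B^2+\tfrac14(X+Z-\xi_2-sB)U\Big].
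\end{multline*}
The terms containing $\xi_2$ and $B$ have minimum $-(1+s^2)U^2/32\geq-U^2/16$. What remains of the bracket is at least
$$\tfrac{19}{16}X^2+\tfrac18XZ+\tfrac{11}{16}Z^2\quad(\vt=0),\qquad\tfrac14X^2-\tfrac12XZ+\tfrac{11}{16}Z^2\quad(\vt=1).$$
Both forms are positive definite. So the bracket is positive definite in $(X,Z,\xi_2,B)$, uniformly for $s\in[0,1]$. For $e_a\in D_2$,
$$\cE^a-\cF^a\geq\tfrac14\xi_1^2+\Big[(\tfrac54-\vt)X^2+Z^2-\vt XZ+\tfrac12B^2+\tfrac14(Z-B)U\Big].$$
Minimizing the bracket over $B$ leaves the positive definite forms
$$\tfrac{39}{32}X^2+\tfrac5{16}XZ+\tfrac{23}{32}Z^2\quad(\vt=0),\qquad\tfrac18X^2-\tfrac38XZ+\tfrac{23}{32}Z^2\quad(\vt=1).$$
This completes the proof of (2).

Finally, let $\delta\omega=0$ and $\vt=1$, so that all $\cF^a$ vanish. By (\ref{eq:nu}) it suffices to show $\cE^a\geq cp^2$. For $m=2$, $i=2$ we have just shown this. For $m=2$, $i=1$ we have shown (\ref{eq:horizontal}) with $W=\lambda_2^2$. In (\ref{eq:horizontal}), $W$ is bounded below by a dimensional constant unless $i=1$ and $\lambda_2\leq\lambda_1/2$. In that last case (\ref{eq:div}) gives $\xi_1^2\leq C((\lambda_1^2-\lambda_m^2)k^2+B^2)$, and (\ref{eq:horizontal}) again controls $p^2\leq\sum_{j<m}\xi_j^2$.
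\end{proof}

\bigskip

We next construct the two-forms to which this lemma will be applied. Let $\cH$ be the completion of the smooth compactly supported two-forms on $\Mt$, self-dual in case (C), in the norm $(\int|d\omega|^2+|\delta\omega|^2)^{1/2}$. Let $\cD$ be the completion of the compactly supported Lipschitz functions in the norm $(\int\kappa w^2+|dw|^2)^{1/2}$. By (\ref{eq:bochner}) and Lemma \ref{lem:pointwise}(1), a smooth compactly supported $\omega$ satisfies
\begin{equation}\label{eq:L2}
\int\kappa|\omega|^2+|du|^2+|dY|^2+|\delta Y|^2\leq\|\omega\|_\cH^2 .
\end{equation}
By weak compactness, every $\omega\in\cH$ is a locally $L^2$ form which satisfies (\ref{eq:L2}) and has $u\in\cD$. For the same reason $\cD$ is closed under composition with Lipschitz functions vanishing at the origin. It contains a smooth positive function $\theta$, namely a sum of bump functions with small coefficients.

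Let $\Pi$ be the orthogonal projection of the $L^2$ one-forms on $\Mt$ onto the closed ones. For a smooth compactly supported one-form $\alpha$ we define $\beta=\beta_\alpha\in\cH$ as follows.

In cases (A) and (B), let $\beta$ solve $\la\beta,\omega\ra_\cH=\int\la\alpha,\delta\omega\ra$ for all $\omega\in\cH$. Then $\Delta\beta=d\alpha$, so $d\beta$ is an $L^2$ harmonic form. By completeness it is coclosed. It is also an $L^2$ limit of forms $d\omega$ with $\omega$ compactly supported, so $d\beta=0$. Hence $\alpha-\delta\beta$ is closed.

In case (C), let $\beta$ solve $\int\la\delta\beta,\delta\omega\ra=\int\la\alpha,\delta\omega\ra$ for all $\omega\in\cH$. Then $\Delta\beta=2(d\alpha)^+$, and $q=\alpha-\delta\beta$ has $(dq)^+=0$. For a cutoff function $\chi$ this gives $\int\chi^2|dq|^2=-\int\chi^2dq\wedge dq\leq C\|\chi\,dq\|_2\,\||d\chi|\,q\|_2$. So $dq=0$ by completeness.

In all cases $\delta\beta$ is orthogonal to the closed $L^2$ forms. Thus $\beta_\alpha$ is smooth, depends linearly on $\alpha$, commutes with deck transformations, and
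\begin{equation}\label{eq:beta}
\delta\beta_\alpha=\alpha-\Pi\alpha,\qquad|\Delta\beta_\alpha|\leq2|d\alpha|,\qquad\|\beta_\alpha\|_\cH\leq2\|\alpha\|_2 .
\end{equation}

\begin{lem}\label{lem:cutoff}
Let $w\in\cD$ be positive and locally Lipschitz. There are compactly supported Lipschitz functions $\chi_j:\Mt\to[0,1]$ with $\chi_j\to1$ almost everywhere and $\int w^2|d\chi_j|^2\to0$.
\end{lem}

\begin{proof}
Choose compactly supported Lipschitz $w_j\to w$ in $\cD$ and almost everywhere, and let $\chi_j=\min(1,\max(0,w_j/w))$. Where $0<\chi_j<1$ we have $w\,d\chi_j=d(w_j-w)+(1-\chi_j)dw$, which tends to zero in $L^2$.
\end{proof}

\begin{thm}\label{thm:L1}
Let $\alpha$ be a smooth compactly supported one-form on $\Mt$, and let $\beta=\beta_\alpha$.
\begin{enumerate}
\item For every bounded Lipschitz function $\psi\geq0$,
$$\int\psi\kappa|\beta|\leq C(n)\int\big(\psi|d\alpha|+|d\psi||\nabla\beta|\big).$$
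In particular $\int\kappa|\beta|<\infty$.
\item If $\delta\alpha=0$, then $\delta\beta=\alpha$, and there is a positive locally Lipschitz $w\in\cD$ with $|\beta|\leq w^2$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $u$, $Y$, $J$ be associated with $\beta$, and let $\chi_j$ be given by Lemma \ref{lem:cutoff} for $u+\theta$. Fix $t>0$, let $\vt$ be the indicator function of $\{u>t\}$, and put
$$f=\frac{\psi\chi_j}{\max(u,t)},\qquad\text{so that}\qquad df=\frac{d(\psi\chi_j)}{\max(u,t)}-\vt f\,\frac{du}u .$$
Then (\ref{eq:bochner}) becomes
$$\int f\la\Delta\beta,\beta\ra=\int f\big(Q(\beta)+\cE_\vt\big)+\frac{\la d(\psi\chi_j),J\ra}{\max(u,t)} .$$
In case (B) with $n=5$ we subtract a second identity. The form $u^{-1}Y\wedge\beta$, extended by zero where $\beta=0$, is locally Lipschitz. Since $d\beta=0$,
\begin{align*}
\frac14\int\big\la\Delta\beta,fu^{-1}*(Y\wedge\beta)\big\ra&=\frac14\int\big\la d*\beta,\,d(fu^{-1}Y)\wedge\beta\big\ra\\
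&=\int f\cF_\vt+\frac{\la d*\beta,\,d(\psi\chi_j)\wedge Y\wedge\beta\ra}{4u\max(u,t)} .
\end{align*}
Let $\Lambda=|du|+|dY|+|\delta Y|+|\delta\beta|$. In every case we obtain
$$\int f\big(\kappa|\beta|^2+\cE_\vt-\cF_\vt\big)\leq C\int\psi|d\alpha|+C\int|d\psi|\Lambda+\frac Ct\int\psi u|d\chi_j|\Lambda .$$
We have $\Lambda\leq C|\nabla\beta|$, and $\Lambda\in L^2$ by (\ref{eq:L2}). So the last term tends to zero as $j\to\infty$. By Lemma \ref{lem:pointwise}(2) and Fatou's lemma,
\begin{equation}\label{eq:L1}
\int\frac{\psi\,\big(\kappa|\beta|^2+\cE_\vt-\cF_\vt\big)}{\max(u,t)}\leq C\int\big(\psi|d\alpha|+|d\psi||\nabla\beta|\big).
\end{equation}
Letting $t\to0$ proves (1).

Suppose $\delta\alpha=0$. Since $H^{n-1}_c(\Mt;\mathbb R)=H_1(\Mt;\mathbb R)=0$, the form $\alpha$ is $\delta$ of a compactly supported two-form. Hence $\Pi\alpha=0$ and $\delta\beta=\alpha$. Off $\supp\alpha$ the form $\beta$ is closed and coclosed. By (\ref{eq:L1}) with $\psi=1$ and Lemma \ref{lem:pointwise}(3), the integral of $|du|^2/u$ over $\{u>t\}\setminus\supp\alpha$ is bounded independently of $t$. Let $\eta$ be a smooth function that vanishes near $\supp\alpha$ and equals one outside a compact set. The functions $\eta(\sqrt u-\sqrt t)_+$ are then bounded in $\cD$, so $\eta\sqrt u\in\cD$. A large multiple of $(\theta^2+\eta^2u)^{1/2}$ is the required $w$.
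\end{proof}

\bigskip

We can now treat hyperbolic subgroups. We use the following results about groups; see \cite{D-K} for the standard ones. By the theorems of Stallings and Dunwoody \cite{D}, a finitely presented group is the fundamental group of a finite graph of groups with finite edge groups and with finite or one-ended vertex groups. It is virtually free if all vertex groups are finite. If the group is hyperbolic, so are the vertex groups. A one-ended hyperbolic group is nonamenable.

Let $H=\la S\mid R\ra$ be a finite presentation of a hyperbolic group. Its Cayley graph $\Gamma$ has an oriented edge $(h,s)$ from $h$ to $hs$ for each $h\in H$ and $s\in S$. Write $\|\cdot\|$ for the $\ell^1$ norm of real $1$-chains and $z_r$ for the cycle defined by a relator $r$. Decomposing a finite cycle $z$ into loops without cancellation, and applying the linear isoperimetric inequality, gives
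\begin{equation}\label{eq:iso}
z=\sum_k a_k\,h_kz_{r_k},\qquad\sum_k|a_k|\leq C\|z\| .
\end{equation}
By a theorem of Mineyev \cite[Theorem 10]{Mi}, there is an equivariant assignment of a finite real $1$-chain $p(g,h)$ to each pair $g,h\in H$ such that $\partial p(g,h)=h-g$ and the cycles
$$c(h_0,h_1,h_2)=p(h_0,h_1)+p(h_1,h_2)-p(h_0,h_2)$$
have uniformly bounded norm.

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:bochner}]
Suppose it fails. Then $\pi_1(M)$ contains a one-ended hyperbolic group $H$. Let $\ell^1(\Gamma)$ be the space of summable $1$-chains, and let $\cZ\subset\ell^1(\Gamma)$ be the closure of the finite cycles. We will construct a bounded equivariant projection of $\ell^1(\Gamma)$ onto $\cZ$, and then show that there is none.

{\em Step 1. Fillings of the relators.} Let $\mu$ be a smooth function of integral one on $\Mt$, supported in a small closed ball whose $H$-translates are disjoint. For $s\in S$ choose a smooth compactly supported one-form $\alpha_s$ with $\delta\alpha_s=s_*\mu-\mu$. For an edge $e=(h,s)$ put $\alpha_e=h_*\alpha_s$, and extend linearly to finite chains. For $r\in R$ the form $\alpha_{z_r}$ is coclosed, so $\alpha_{z_r}=\delta b_r$ for a smooth compactly supported two-form $b_r$. Let $\gamma_r=\beta_{\alpha_{z_r}}$. By Theorem \ref{thm:L1},
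$$\delta(b_r-\gamma_r)=0,\qquad|b_r|+|\gamma_r|\leq w^2\quad\text{for all }r\in R,$$
for some positive locally Lipschitz $w\in\cD$.

The function $\sum_{h\in H}|\gamma_r(hx)|$ is locally bounded. Indeed, interior estimates bound $\sup|\gamma_r|$ on a small ball by the integral of $|\gamma_r|$ and the supremum of $|\Delta\gamma_r|$ on the doubled ball, with the same constant for all translates of the ball. Summing over the translates gives a finite bound, because $\int\kappa|\gamma_r|<\infty$ and $\Delta\gamma_r$ has compact support.

{\em Step 2. A partition of unity.} Choose a smooth $H$-invariant function $\zeta:\Mt\to[0,1]$ whose support is compact modulo $H$ and which equals one near the supports of $\mu$, the $\alpha_s$ and the $b_r$. Choose a smooth compactly supported $\varphi_0\geq0$ which vanishes on $h(\supp\mu)$ for $h\neq1$, and such that the translates of $\{\varphi_0>0\}$ cover $\supp\zeta$. Let
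$$\varphi=(1-\zeta)w+\zeta\varphi_0,\qquad\varphi_h=h_*\varphi,\qquad\rho_h=\frac{\varphi_h^2}{\sum_g\varphi_g^2},\qquad G=\sum_h|d\rho_h| .$$
Since $\kappa$ is bounded below on $\supp\zeta$, we have $\int\kappa\varphi^2+|d\varphi|^2<\infty$. Thus $\Phi=(\varphi_h)_{h\in H}$ is a $W^{1,2}_{loc}$ map into $\ell^2(H)$, and $|\Phi|$ is locally bounded away from zero. The $\rho_h$ are the squares of the coordinates of $\Phi/|\Phi|$. So $\sum\rho_h=1$, $\sum d\rho_h=0$ and $G\leq2|d\Phi|/|\Phi|$. In particular the invariant function $G$ is locally $L^2$, and
$$\int_{\Mt}\varphi^2G^2=\int_{\Mt/H}|\Phi|^2G^2\leq4\int_{\Mt}|d\varphi|^2<\infty .$$
On $\{\zeta\leq\frac12\}$ we have $|\gamma_r|\leq4\varphi^2$. The set $\{\zeta>\frac12\}$ is relatively compact modulo $H$, and there we use the local bound of Step 1. It follows that
\begin{equation}\label{eq:fisher}
\int_{\Mt}(|b_r|+|\gamma_r|)\,G^2<\infty .
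\end{equation}

{\em Step 3. The cocycle as a differential form.} Define $\cZ$-valued forms
$$\Omega=\sum c(h_0,h_1,h_2)\,\rho_{h_0}\,d\rho_{h_1}\wedge d\rho_{h_2},\qquad A=\sum c(1,h_1,h_2)\,\rho_{h_1}\,d\rho_{h_2}.$$
Since $c$ is bounded, $\|\Omega\|\leq CG^2$ and $\|A\|\leq CG$, and the series converge absolutely in $L^1_{loc}$ and $L^2_{loc}$ respectively. The form $\Omega$ is equivariant. The identity
$$c(h_0,h_1,h_2)=c(1,h_1,h_2)-c(1,h_0,h_2)+c(1,h_0,h_1)$$
shows that $\Omega=dA$ in the sense of distributions. Let $\chi_j$ be the cutoff functions of Lemma \ref{lem:cutoff} for $w$. As $b_r-\gamma_r$ is coclosed,
\begin{align*}
\Big\|\int\chi_j\la b_r-\gamma_r,\Omega\ra\Big\|&=\Big\|\int\la b_r-\gamma_r,d\chi_j\wedge A\ra\Big\|\\
&\leq C\Big(\int w^2|d\chi_j|^2\Big)^{1/2}\Big(\int(|b_r|+|\gamma_r|)G^2\Big)^{1/2}.
\end{align*}
By (\ref{eq:fisher}) and dominated convergence,
\begin{equation}\label{eq:stokes}
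\int\la b_r,\Omega\ra=\int\la\gamma_r,\Omega\ra .
\end{equation}

{\em Step 4. The projection.} In the interior of $\{\zeta=1\}$ the $\rho_h$ are smooth and locally finite. There the equivariant form $A_0=\sum p(h_1,h_2)\rho_{h_1}d\rho_{h_2}$ satisfies $dA_0=\Omega$ and $\partial A_0=d\big(\sum\rho_hh\big)$. For an edge $e$ let $L(e)=\int\la\alpha_e,A_0\ra$, a finite $1$-chain. Since $\rho_h=1$ on $\supp h_*\mu$, integration by parts gives $\partial L(e)=\partial e$. By (\ref{eq:stokes}),
$$L(z_r)=\int\la\delta b_r,A_0\ra=\int\la\gamma_r,\Omega\ra .$$
For $N>0$ define
$$P(e)=e-L(e)+\int_{\{G^2\leq N\kappa\}}\la\beta_{\alpha_e},\Omega\ra\ \in\cZ .$$
The integral converges by Theorem \ref{thm:L1}(1). The map $P$ is equivariant, so it extends to a bounded operator $\ell^1(\Gamma)\to\cZ$. Moreover
$$P(z_r)-z_r=-\int_{\{G^2>N\kappa\}}\la\gamma_r,\Omega\ra,$$
which tends to zero as $N\to\infty$ by (\ref{eq:fisher}). By (\ref{eq:iso}) we can fix $N$ so that $\|Pz-z\|\leq\frac12\|z\|$ on $\cZ$. Then $P'=(P|_\cZ)^{-1}P$ is a bounded equivariant projection onto $\cZ$.

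{\em Step 5. The contradiction.} Let $q(h)$ be the image under $I-P'$ of an edge path from $1$ to $h$. It does not depend on the path, and $q(gh)=q(g)+g\,q(h)$. Since $\partial q(h)=h-1$, the norm $\|q(h)\|$ is at least the word length of $h$. So $q$ is unbounded.

We show that $q$ is bounded, by the usual argument for the vanishing of first $\ell^1$-cohomology. Let $F_s(g)$ be the coefficient of the edge $(1,s)$ in $q(g)$. Then
\begin{equation}\label{eq:cocycle}
\sum_{s\in S}\sum_{g\in H}|F_s(gh)-F_s(g)|=\|q(h)\| .
\end{equation}
Taking $h\in S$ shows that $F_s$ has summable gradient on $\Gamma$. By the coarea formula, the number of edges leaving $\{F_s>t\}$ is an integrable function of $t$. As $H$ has one end, almost all of these sets are finite or cofinite. Hence there is $t_s$ such that $\{F_s>t\}$ is finite for $t>t_s$ and cofinite for $t<t_s$. The number $t_s$ is finite, since every nonempty proper subset has a boundary edge. By nonamenability, the size of a finite set is at most a constant times the size of its boundary. The coarea formula now gives $F_s-t_s\in\ell^1(H)$. By (\ref{eq:cocycle}), $\|q(h)\|\leq2\sum_s\|F_s-t_s\|_{\ell^1}$ for all $h$. This is the desired contradiction.
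\end{proof}

\bigskip

For the remaining proofs we assume that $\kappa$ is constant and $\Ric\geq-K$, with $K\geq0$. Constants depend only on $n,\kappa,K$ unless another dependence is indicated. Let $V(x)=\vol B(x,1)$ in $\Mt$. We use three standard consequences of the Ricci bound.

First, by the Bishop--Gromov theorem, $V\leq C$ and volumes of balls of bounded radius are doubling.

Second, let $\bar\phi(y)$ denote the mean of a function $\phi\in W^{1,2}_{loc}$ over $B(y,1)$. The Poincar\'e inequality of Buser \cite{Bu} gives
\begin{equation}\label{eq:poincare}
|\bar\phi(y)-\bar\phi(y')|\leq\frac C{V(y)}\int_{B(y,2)}|d\phi|\qquad\text{if }d(y,y')\leq1 .
\end{equation}

Third, in each of the cases (A), (B), (C) we have $\la\cR\beta,\beta\ra\geq-K|\beta|^2$. So if $\Delta\beta=0$ on $B(x,1)$, then $|\beta|$ is a weak subsolution of $\Delta|\beta|\leq K|\beta|$. The mean value inequality \cite{SC} bounds $|\beta|$ on $B(x,\frac12)$ by a constant times its mean over $B(x,1)$. Combining this with the Caccioppoli inequality gives
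\begin{equation}\label{eq:local}
\int_{B(x,1/4)}|\nabla\beta|\leq C\int_{B(x,1)}|\beta| .
\end{equation}

\begin{lem}\label{lem:decay}
There is $\e=\e(n,\kappa,K)>0$ with the following properties.
\begin{enumerate}
\item If $\alpha$ is an $L^2$ one-form vanishing outside $B(x,r)$, $r\geq1$, then
$$\int e^{\e d(x,\cdot)}|\Pi\alpha|\leq C_r\,V(x)^{1/2}\|\alpha\|_2 .$$
\item If $\alpha'$ is an $L^2$ one-form with $|\alpha'|\leq1$ that vanishes on $B(x,R)$, then
$$\frac1{V(x)}\int_{B(x,2)}|\Pi\alpha'|\leq Ce^{-\e R}.$$
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we may assume by density that $\alpha$ is smooth with compact support in $B(x,r)$. Let $\beta=\beta_\alpha$, which is in $L^1$ by Theorem \ref{thm:L1}, and let $\varrho=d(x,\cdot)$. Put $\psi=\eta\,e^{\e\min(\varrho,N)}$, where $\e\leq1$ and $\eta=\min(1,\max(0,\varrho-r-1))$. Let $I=\int_{B(x,r+3)}|\beta|$. Covering by balls of bounded overlap and using (\ref{eq:local}), we get
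$$\int_{\{\varrho\geq r+1\}}e^{\e\min(\varrho,N)}|\nabla\beta|\leq C\int\psi|\beta|+C_rI,\qquad\int_{\{r+1\leq\varrho\leq r+2\}}|\nabla\beta|\leq CI .$$
Since $\psi$ vanishes on $\supp\alpha$, Theorem \ref{thm:L1}(1) gives
$$\int\psi|\beta|\leq C\e\int\psi|\beta|+C_rI .$$
Fix $\e$ with $C\e\leq\frac12$, and let $N\to\infty$. This yields $\int_{\{\varrho\geq r+1\}}e^{\e\varrho}|\nabla\beta|\leq C_rI$. By (\ref{eq:L2}) and (\ref{eq:beta}), $I\leq C_rV(x)^{1/2}\|\alpha\|_2$. Outside $B(x,r+1)$ we have $\Pi\alpha=-\delta\beta$. Inside this ball we use $\|\Pi\alpha\|_2\leq\|\alpha\|_2$. This proves (1).

If $\alpha$ vanishes outside $B(x,2)$, then by (1) and the symmetry of $\Pi$,
$$\Big|\int\la\Pi\alpha',\alpha\ra\Big|=\Big|\int\la\alpha',\Pi\alpha\ra\Big|\leq Ce^{-\e R}V(x)^{1/2}\|\alpha\|_2 .$$
This bounds the $L^2$ norm of $\Pi\alpha'$ on $B(x,2)$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
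Let $y,z$ be the endpoints of $\sigma$, and let $x$ lie on a minimizing geodesic from $y$ to $z$. We may assume that $x$ has distance at least $2$ from both $y$ and $z$. Put $t=d(y,x)$ and
$$\phi=\min\big(1,\max(0,d(y,\cdot)-t)\big).$$
Then $\bar\phi(z)-\bar\phi(y)=1$. The form $d\phi$ is closed, bounded and compactly supported, so $\Pi\,d\phi=d\phi$. Write $d\phi=\alpha+\alpha'$, where $\alpha$ is the part of $d\phi$ in $B(x,r)$ and $r$ is to be chosen. Since $\Mt$ is simply connected, $\phi=\phi_1+\phi_2$ with $d\phi_1=\Pi\alpha$ and $d\phi_2=\Pi\alpha'$.

We estimate $\phi_2$ along the geodesic. The point of the geodesic at distance $t+s$ from $y$ has distance at least
$$\max(|s|-1,\,r-|s|)\geq(|s|+r-2)/3$$
from $\supp\alpha'$. Apply (\ref{eq:poincare}) and Lemma \ref{lem:decay}(2) at unit steps along the geodesic and sum. This gives $|\bar\phi_2(z)-\bar\phi_2(y)|\leq Ce^{-\e r/3}$. Fix $r=r(n,\kappa,K)$ so that the right side is at most $\frac12$. Then $|\bar\phi_1(z)-\bar\phi_1(y)|\geq\frac12$.

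We estimate $\phi_1$ along $\sigma$. Choose points $y=z_0,\dots,z_N=z$ on $\sigma$ with consecutive distances at most one and with $N$ minimal. Nonconsecutive points are more than one apart, so the balls $B(z_k,2)$ have bounded overlap. Let $R=d(x,\sigma)$. By (\ref{eq:poincare}) and Lemma \ref{lem:decay}(1),
$$\frac12\leq\frac Cv\int_{\{d(x,\cdot)\geq R-2\}}|\Pi\alpha|\leq\frac Cv\,e^{-\e R}\,V(x)^{1/2}\|\alpha\|_2\leq\frac Cv\,e^{-\e R}.$$
Hence $R\leq R_0:=C(1+\log^+(1/v))$.

Suppose now that $V\geq v$ everywhere, and fix $o\in\Mt$. The components of the shells $\{k-1<d(o,\cdot)<k+1\}$, $k\in\Z$, form an open cover of multiplicity at most two. The Urysohn $1$-width is at most the supremum of their diameters. Let $y,z$ lie in one component. If $k\leq R_0+4$, then $d(y,z)\leq2R_0+10$. Otherwise, let $x$ be the point with $d(o,x)=k-R_0-2$ on a minimizing geodesic from $o$ to $y$. Join $o$ to $z$ by a minimizing geodesic, and then $z$ to $y$ within the component. The point $x$ is within $R_0$ of this path, hence of its first part. It follows that $d(y,z)\leq4R_0+6$.
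\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{thm:bochner}]
Let $H\subset\pi_1(M)$ be finitely generated. Map its Cayley graph equivariantly into $\Mt$, sending the vertex $h$ to $ho$. The image is compact modulo $H$, so $V\geq v>0$ on it. By Theorem \ref{thm:width} there is $R_0$ such that, for all $g,h\in H$, a minimizing geodesic from $go$ to $ho$ lies within $R_0$ of the image of every edge path from $g$ to $h$.

In particular this geodesic stays at bounded distance from the orbit $Ho$. Since the action is proper, there is an edge path $\ell$ from $g$ to $h$ whose image stays at bounded distance from the geodesic. By properness again, there is $D$, independent of $g$ and $h$, such that each vertex of $\ell$ lies within word distance $D$ of every edge path from $g$ to $h$.

Apply this to a word geodesic from $g$ to $h$. Since $\ell$ joins its endpoints, every vertex of the word geodesic is in turn within $2D+1$ of $\ell$. Thus every path from $g$ to $h$ passes within $3D+2$ of the midpoint of the word geodesic. By Manning's criterion \cite[Theorem 4.6]{Ma}, a geodesic space with this bottleneck property is quasi-isometric to a tree. A finitely generated group quasi-isometric to a tree is virtually free \cite{D-K}.

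This completes the proof of Theorem \ref{thm:bochner} and, by Lemma \ref{lem:pic}, of Theorem \ref{thm:main}.
\end{proof}

\begin{rem}\label{rem:example}
The following example is a complete variant of the metrics on the product of a surface and a sphere used by Chow and Wang \cite{C-W2}. Let $\varphi$ be the bounded positive radial function on the hyperbolic plane $\mathbb H^2$ with $\Delta\varphi=\varphi/4$. For small $\e>0$ put $f=\e\varphi$, and give $\mathbb H^2\times S^{n-2}$ the complete metric $g_{\mathbb H^2}+f^2g_{S^{n-2}}$.

By Harnack's inequality and interior estimates, $df/f$ and $\nabla^2f/f$ are bounded. So the curvature operator is a bounded term plus $f^{-2}$ times the projection onto $\Lambda^2TS^{n-2}$. If this projection vanishes on an isotropic plane $\pi$, then $\pi$ is spanned by an isotropic vector tangent to $\mathbb H^2$ and a vector tangent to the sphere, and $K(\pi)=\Delta f/2f=1/8$. By compactness, $K(\pi)\geq1/16$ for all isotropic $\pi$ when $\e$ is small. The sectional curvature is bounded below.

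Thus Theorem \ref{thm:main}(ii) applies to manifolds with $\pi_{n-2}\neq0$, which does not occur for compact PIC manifolds \cite{C-W1}. Moreover, each slice $\mathbb H^2\times\{\mathrm{pt}\}$ is isometrically embedded. Along a semicircle of radius $r$ about the origin, $\log(1/V)\leq C(1+r)$, while the geodesic joining its endpoints passes through the origin, at distance $r$ from the semicircle. So the logarithm in the distance bound of Theorem \ref{thm:width} cannot be replaced by a function of slower growth.
\end{rem}

\end{document}
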